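\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\p{\partial}
\def\G{\Gamma}
\def\e{\epsilon}
\def\hM{\widehat M}
\def\cC{\mathcal C}
\def\cP{\mathcal P}

\begin{document}

\title[Unconditional stability of travel time tomography]{A priori estimates and unconditional stability of travel time tomography in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the travel times between boundary points of a simple Riemannian surface control its geometry. Each derivative of the curvature is bounded in terms of finitely many derivatives of the boundary distance function and lower bounds on that function and its mixed second derivative. No bound on the metric is assumed, and its conformal class is unknown. It follows that the boundary distance map is a homeomorphism from simple metrics, modulo the natural gauge, onto a closed set of data. Its inverse is H\"older continuous with constants that depend on the data alone. We apply this to the estimation of an anisotropic medium from discrete, noisy travel times.
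\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be the closed unit disc, and identify $\p M$ with $\R/2\pi\mathbb Z$. For a smooth Riemannian metric $g$ on $M$, let $\G_g(\xi,\eta)$ be the distance between the boundary points $\xi$ and $\eta$. Travel time tomography, also called the boundary rigidity problem, asks to what extent $\G_g$ determines $g$. Diffeomorphisms that fix $\p M$ pointwise do not change $\G_g$, so this gauge is unavoidable.

The metric is \emph{simple} if $\p M$ is strictly convex, every geodesic reaches $\p M$, and there are no conjugate points. Michel \cite{Mi} conjectured that simple metrics are determined by their boundary distances. Mukhometov \cite{Mu} had proved this within a conformal class, and Pestov and Uhlmann \cite{PU} proved it for all simple surfaces. For higher dimensions see \cite{BI,SU,SUV16,SUV21}, and for general background see \cite{PSU}.

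\subsection{Stability estimates for the deterministic inverse problem}

For simple metrics $n_1^2|dx|^2$ and $n_2^2|dx|^2$ on a planar domain, Mukhometov proved
\begin{equation}\label{mukh}
\|n_1-n_2\|_{L^2}\le (2\pi)^{-1/2}\|\p_\xi(\G_1-\G_2)\|_{L^2},
\end{equation}
where $\G_1,\G_2$ are their boundary distance functions. Related conformal estimates are in \cite{Be,LZ,TZ}. The estimates known to us in stronger norms, or for anisotropic metrics, are \emph{conditional}. The H\"older estimates of \cite{Wa,SU,SUV16} assume bounds on many derivatives of the unknown metrics. The statistical theory of Tarikere and Zhou \cite{TZ} assumes bounds on the conformal factor, on its derivatives, and on the differential of the exponential map.

Such hypotheses concern the very object that is being sought. They leave open whether well-behaved travel times can come from media of arbitrarily large curvature, and whether convergent data can come from metrics that have no smooth limit. We prove that neither happens in dimension two.

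\begin{Definition}
Let $|\xi-\eta|$ denote distance in $\R/2\pi\mathbb Z$. Let $\G$ be a symmetric function on $\p M\times\p M$ that vanishes on the diagonal and is positive elsewhere. We call $\G$ \emph{regular} if $\G^2$ is smooth, $\mu:=\p_\xi\p_\eta\G$ is positive off the diagonal, and
\[
[\G]_m:=\|\G^2\|_{C^m}+\sup_{\xi\ne\eta}\frac{|\xi-\eta|}{\G(\xi,\eta)}+\sup_{\xi\ne\eta}\frac{|\xi-\eta|}{\mu(\xi,\eta)}<\infty .
\]
Regular functions are given the topology of $C^\infty$ convergence of $\G^2$.
\end{Definition}

The boundary distance function of a simple metric is regular; see the proof of Lemma \ref{collar}. We fix the gauge by uniformization.

\begin{Definition}
Let $\phi:(M,g)\to(M,|dz|^2)$ be the conformal diffeomorphism that fixes $1,i,-1$. Define $\sigma$ and the circle diffeomorphism $\beta$, with $\beta(0)=0$, by
\[
g=\phi^*(e^{2\sigma}|dz|^2),\qquad \phi(e^{i\xi})=e^{i\beta(\xi)}.
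\]
Fix a smooth $a:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Put $E_\beta(te^{i\xi})=te^{i\xi+ia(t)(\beta(\xi)-\xi)}$. The \emph{normal form} of $g$ is $g^\flat=E_\beta^*(e^{2\sigma}|dz|^2)$.
\end{Definition}

Thus $g^\flat$ is the pullback of $g$ by a diffeomorphism fixing $\p M$, and metrics related by such a diffeomorphism have the same normal form. Our main result is the following a priori estimate.

\begin{Theorem}\label{main}
For every $k$ there is an $m$ with the following property. For every $A$ there is a $C$ such that each smooth simple metric $g$ with $[\G_g]_m\le A$ satisfies
\[
\|\sigma\|_{C^k}+\|\beta\|_{C^k}+\|\beta^{-1}\|_{C^k}\le C .
\]
In particular, the Gauss curvature and its first $k-2$ covariant derivatives are bounded in terms of $k$ and $A$.
\end{Theorem}

This is a counterpart, for travel times, of the compactness of isospectral surfaces \cite{OPS}. It turns the uniqueness theorem of Pestov and Uhlmann into a well-posedness theorem.

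\begin{Theorem}\label{closed}
Let $g_j$ be smooth simple metrics, and suppose that $\G_{g_j}$ converges to a regular function $\G$. Then $g_j^\flat$ converges in $C^\infty$ to a simple metric $g$, and $\G_g=\G$. Consequently, $g\mapsto\G_g$ is a homeomorphism from the simple metrics in normal form onto a closed subset of the regular functions.
\end{Theorem}

For a sequence $\mathbf A=(A_m)$, let $\mathcal G(\mathbf A)$ be the set of smooth simple metrics with $[\G_g]_m\le A_m$ for all $m$. Every smooth simple metric lies in such a set.

\begin{Theorem}\label{stable}
Let $0<\vartheta<1$.
\begin{enumerate}
\item There is $C=C(\mathbf A,\vartheta)$ such that for all $g_1,g_2\in\mathcal G(\mathbf A)$,
\[
\inf_\psi\|g_1^\flat-\psi^*g_2\|_{C^2}\le C\|\G_{g_1}-\G_{g_2}\|_{L^\infty}^\vartheta ,
\]
where $\psi$ runs over the diffeomorphisms fixing $\p M$.
\item Fix a smooth metric $\bar g$ and an integer $k$. There is an $m$ such that, for simple metrics $g_j=n_j^2\bar g$ with $[\G_{g_j}]_m\le A$,
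\[
\|\log n_1\|_{C^k}\le C,\qquad \|n_1-n_2\|_{C^k}\le C\|\G_{g_1}-\G_{g_2}\|_{L^2}^\vartheta ,
\]
where $C=C(\bar g,k,\vartheta,A)$.
\end{enumerate}
\end{Theorem}

\begin{remark}
The metrics need not be known near the boundary, or close to each other or to a reference metric. Our proof is two-dimensional, and we make no claim in higher dimensions.
\end{remark}

\subsection{The statistical inverse problem}

We use the observation model of \cite{TZ}, but without fixing a conformal class. The data are
\[
Z_i=\log\G_{g_0}(X_i,Y_i)+\varepsilon_i,\qquad i=1,\dots,N,
\]
where the pairs $(X_i,Y_i)$ are uniform on $\p M\times\p M$, the $\varepsilon_i$ are standard normal, and all are independent.

\begin{Corollary}\label{stat}
For every $\mathbf A$ and $\omega<1/2$ there is an estimator $\hat g_N$ such that, for each $g_0\in\mathcal G(\mathbf A)$,
\[
P^N_{g_0}\Big(\inf_\psi\|g_0^\flat-\psi^*\hat g_N\|_{C^2}>N^{-\omega}\Big)\to0\qquad\text{as }N\to\infty.
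\]
\end{Corollary}

Apart from smoothness and simplicity of $g_0$, the hypotheses here concern only the regression function.

To prove Theorem \ref{main} we study the distance $r(\xi,x)$ from a source $\xi$ to an interior point $x$. An exact transport equation for the angle between two rays bounds all $\xi$-derivatives of $\Delta_xr$ in $L^2$. This bound is scale invariant and just fails to give pointwise information. We remove the defect using a pseudodifferential operator that is determined by the data. Regularity in $\xi$ is then converted into regularity in $x$.

Several ingredients are borrowed. The energy identity is Mukhometov's \cite{Mu}, and the commutator formula for the Hilbert transform is due to Pestov and Uhlmann \cite{PU}. The function $S$ below is the Grunsky kernel of a circle diffeomorphism. Identity \eqref{hopf} is a variant of Hopf's integration of the Riccati equation \cite{Ho}, and our use of small local energy follows Struwe \cite{St}. The guiding picture, in which the geodesics through a point bound a holomorphic disc, comes from \cite{LM,BMP}, although the proof uses no twistor theory.

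Section \ref{sec2} proves Theorem \ref{main}. Section \ref{sec3} derives the stability and statistical results.

\section{A priori estimates}\label{sec2}

Fix $k$ and a smooth simple metric $g$. A quantity is \emph{controlled} if it is bounded in terms of $k$ and an upper bound for $[\G_g]_m$, with $m=m(k)$ large. A function is controlled if its derivatives are, up to the order needed. Only finitely many derivatives are used, and their number depends only on $k$. We write $C$ and $c$ for positive constants with $C$ and $1/c$ controlled. Every object built from $g$ is smooth; the issue is the size of the constants.

\subsection{Attaching a collar}

The length element of $\p M$ is read off from $\G=\G_g$ at the diagonal. After a controlled reparametrization and dilation, we may assume that $\xi$ is arc length.

\begin{Lemma}\label{collar}
There are $\e\ge c$ and a simple extension $(\hM,g)$ of $(M,g)$ with the following properties, where $\rho$ is the distance to $\p\hM$, $M_j=\{\rho\ge j\e\}$ and $\cC=\{\e\le\rho\le9\e\}$.
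\begin{enumerate}
\item $M=M_{10}$. On $\hM\setminus M$ the metric is controlled in boundary normal coordinates, and the level curves of $\rho$ have curvature at least $c$.
\item For a unit vector over $\cC$, the endpoints of its geodesic on $\p\hM$, the directions there, and the distances to them are controlled functions of the vector.
\item The Jacobi field with $J=0$, $\dot J=1$ at the initial point of a geodesic of $\hM$ satisfies $c\le J\le C$ over $\cC$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We begin with a quantitative form of boundary determination \cite{LSU}. Near $\p M$ write $g=dy^2+h(\xi,y)^2d\xi^2$ with $y\ge0$, and put $h_j=\p_y^jh|_{y=0}$. Then $h_0=1$, and $\kappa=-h_1$ is the curvature of $\p M$. Writing a short chord as $t\mapsto(\xi+\lambda t,\lambda^2Y(t))$ with $Y(0)=Y(1)=0$, we have
\begin{align*}
\G(\xi,\xi+\lambda)&=\lambda\min\int_0^1(h^2+\lambda^2\dot Y^2)^{1/2}dt\\
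&=\lambda+\lambda^3\min\int_0^1\big(\tfrac12\dot Y^2-\kappa Y+O(\lambda)\big)dt .
\end{align*}
At $\lambda=0$ the minimizer $Y_0=\frac\kappa2t(1-t)$ is nondegenerate. So the Taylor coefficients of $\G$ in $\lambda$ are universal polynomials in the $h_j$ and their $\xi$-derivatives. The coefficient of $\lambda^3$ is $-\kappa^2/24$. Hence $\mu\sim\kappa^2\lambda/4$ and $\kappa\ge c$. For $j\ge2$, the coefficient of $\lambda^{2j+1}$ is $\frac{h_j}{j!}\int_0^1Y_0^j\,dt$ plus terms involving only $h_1,\dots,h_{j-1}$. By induction, the $h_j$ are controlled.

By Borel's lemma there is a controlled smooth metric $\hat g=dy^2+\hat h^2d\xi^2$ on $|y|\le c$ with the same Taylor series as $g$ at $y=0$. Indeed, the terms of very high order can be cut off so near $y=0$ that they do not affect the required norms. Extend $g$ by $\hat g$ to $y<0$.

The chord from $\xi$ to $\eta=\xi+\lambda$ meets $\p M$ at angles $\alpha,\alpha'$ with $\cos\alpha=-\p_\xi\G$ and $\cos\alpha'=\p_\eta\G$. Since $\sin\alpha\,\p_\lambda\alpha=\mu$, the map $\lambda\mapsto\alpha$ is a controlled diffeomorphism $[0,2\pi]\to[0,\pi]$ with controlled inverse. Thus the exit point, exit angle and length are controlled functions of $(\xi,\alpha)$.

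Consider the transfer map that follows a geodesic from a curve $y=\mathrm{const}<0$ back to that curve and records its length. It is controlled away from the geodesics tangent to $\p M$. Near those geodesics, compare it with the transfer map of $\hat g$. Let $\tau$ be the maximum of $y$ along the $\hat g$-geodesic; this is a controlled coordinate on the space of incoming geodesics. The two maps coincide for $\tau\le0$. For $\tau\ge0$ both are controlled functions of $\sqrt\tau$ and the remaining coordinate, and they have the same Taylor series at $\sqrt\tau=0$. Their difference is therefore a controlled function of $\tau$, with half as many derivatives. So the transfer map is controlled.

The matrix carrying $(J,\dot J)$ across a chord of length $L$ is obtained from the differential of this map. It is therefore controlled, and it equals $\mathrm{Id}+O(L)$ by comparison with $\hat g$. Its upper right entry is
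\begin{equation}\label{entry}
\sin\alpha\sin\alpha'/\mu\ge cL .
\end{equation}
Fix a small $\delta$, then a much smaller $\e$, and attach the collar $-10\e\le y\le0$. Geodesics spend time $O(\sqrt\e)$ in it. Let $J$ be as in (3). If the chord in $M$ is absent or $L\le\delta$, then $\dot J\ge1/2$ in the collar, and $J$ loses at most half its value across the chord. If $L\ge\delta$, then $J\ge c\delta$ on the outgoing piece, by \eqref{entry}. In either case $J$ is positive at both ends of the chord. It is then positive along the chord, since $M$ has no conjugate points. Hence $\hM$ is simple, and (1)--(3) hold.
\end{proof}

\subsection{Distance functions and the energy identity}

From now on $\xi,\eta,\zeta$ denote points of $\p\hM$, parametrized by normal projection to $\p M$, and $x\in D:=M_1$. Put
\[
r=\operatorname{dist}(\xi,x),\quad e=\nabla r,\quad U=\Delta r,\quad p=\p_\xi r,\quad q=\langle\p_\xi e,e^\perp\rangle,
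\]
where $\perp$ is positive rotation by a right angle. The map $\xi\mapsto e(\xi,x)$ is a diffeomorphism onto the unit circle at $x$, and $q>0$ is its angular speed. With $K$ the Gauss curvature,
\begin{gather}
\nabla e=U\,e^\perp\otimes e^\perp,\qquad e\cdot\nabla U+U^2+K=0,\label{ricc}\\
\nabla p=q\,e^\perp,\qquad\nabla q=\p_\xi(Ue^\perp),\qquad\oint q\,d\xi=2\pi .\label{pq}
\end{gather}

Let $\eta(\xi,x)$ be the exit point of the geodesic from $\xi$ through $x$. The number $p$ determines the initial direction of that geodesic, and $\eta$ is a controlled function of $(\xi,p)$, with $|\xi-\eta|\ge c$. The product of $q$ with the Jacobi field of Lemma \ref{collar}(3) is the normal component of $\p_\xi$ at the source, up to sign. So $r,e,q,1/q$ and $\eta$ are controlled on $\p\hM\times\cC$. The area of $D$ is controlled by Santal\'o's formula.

\begin{Lemma}\label{energy}
For smooth $u(\xi,x)$, put $a=e\cdot\nabla u$ and $b=e^\perp\cdot\nabla u$. Then
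\begin{equation}\label{en}
\int_D\oint q|\nabla u|^2\,d\xi\,dA\le2\int_D\oint b\,\p_\xi a\,d\xi\,dA+C\|u\|^2_{H^1(\p\hM\times\p D)} .
\end{equation}
\end{Lemma}

\begin{proof}
Differentiating $\nabla u=ae+be^\perp$ in $\xi$ gives
\[
\nabla u\wedge\nabla\p_\xi u=a\,\p_\xi b-b\,\p_\xi a+q|\nabla u|^2 .
\]
Integrate, by parts in $\xi$ on the right and by Stokes' theorem on the left.
\end{proof}

If $a$ is independent of $\xi$, then \eqref{en} bounds $2\pi\|a\|^2_{L^2(D)}$ by the boundary term. Let $If(\xi,\eta)$ be the integral of $f$ along the geodesic from $\xi$ to $\eta$. Taking for $u$ the integral of $f$ from $\xi$ to $x$, we obtain
\begin{equation}\label{lin}
\|f\|_{L^2}\le C\|If\|_{H^1},\qquad f\in C_c^\infty(M_2).
\end{equation}

\begin{Lemma}\label{sob}
If $v$ is controlled on $\cC$ and $\|\Delta v\|_{L^2(D)}\le C$, then $\|v\|_{L^\infty(D)}$ and $\|\nabla v\|_{L^2(D)}$ are controlled.
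\end{Lemma}

\begin{proof}
After a cutoff, $v$ vanishes near $\p D$. Domains $V$ in a simple surface satisfy $|\p V|^2\ge c|V|$ with a universal constant \cite{Cr}. Let $m(t)$ be the area of $\{v>t\}$, for $t>0$. The coarea formula and the divergence theorem give
\[
c\,m\le-m'\int_{v>t}|\Delta v|\le-m'\,m^{1/2}\|\Delta v\|_{L^2}.
\]
Hence $\max v\le C|D|^{1/2}\|\Delta v\|_{L^2}$, and likewise for $-v$. Finally, $\|\nabla v\|_{L^2}^2\le\|v\|_{L^2}\|\Delta v\|_{L^2}$.
\end{proof}

\subsection{Regularity in the source: integral estimates}

For two sources $\xi,\zeta$, let $\theta$ be the angle at $x$ from $e(\zeta,x)$ to $e(\xi,x)$. Define
\[
S(\xi,\zeta,x)=\log\frac{|e(\xi,x)-e(\zeta,x)|}{|e^{i\xi}-e^{i\zeta}|},\qquad S^*(\xi,\zeta,x)=S(\eta(\xi,x),\zeta,x).
\]
Both functions are smooth, including at $\zeta=\xi$ and $\zeta=\eta$, because $\xi\mapsto e(\xi,x)$ is a diffeomorphism. They are controlled for $x\in\cC$.

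The numerators in $S$ and $S^*$ are $2|\sin(\theta/2)|$ and $2|\cos(\theta/2)|$. The denominators are constant along the geodesics from $\xi$. By \eqref{ricc},
\[
\nabla\theta=U(\xi)e^\perp(\xi)-U(\zeta)e^\perp(\zeta),\qquad\text{so}\qquad e(\xi)\cdot\nabla\theta=-U(\zeta)\sin\theta .
\]
It follows that
\begin{equation}\label{key}
e(\xi)\cdot\nabla(S-S^*)=-U(\zeta),\qquad e(\xi)\cdot\nabla(S+S^*)=-U(\zeta)\cos\theta .
\end{equation}

\begin{Proposition}\label{L2}
For each $j$ in the range needed,
\begin{gather*}
\sup_\xi\|\p_\xi^jU(\xi,\cdot)\|_{L^2(D)}\le C,\qquad\sup_{x\in D}\|\eta(\cdot,x)\|_{C^j}\le C,\\
\int_D\|q(\cdot,x)\|^2_{H^j}\,dA\le C .
\end{gather*}
\end{Proposition}

\begin{proof}
Fix $\zeta$ and apply Lemma \ref{energy} to $u=\p_\zeta^j(S-S^*)$. By \eqref{key}, $a=-\p_\zeta^jU(\zeta,x)$ does not depend on $\xi$. The boundary term is controlled, which proves the first bound.

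Lemma \ref{sob}, applied to $\p_\xi^jr$, now controls $\p_\xi^jr$ in $L^\infty$ and $\p_\xi^je$ in $L^2(D)$. The former controls $p(\cdot,x)$, and hence $\eta(\cdot,x)$. Since $q=e\wedge\p_\xi e$ and $|e|=1$, the Gagliardo--Nirenberg inequality on the circle gives $\|q\|_{H^j}\le C\|e\|_{H^{j+1}}$ at each $x$. The last bound follows.
\end{proof}

\subsection{Regularity in the source: pointwise estimates}

Let $\cP=\{(\xi,\eta):\xi\ne\eta\}$ be the space of oriented geodesics of $\hM$, with the Liouville measure $|dp\,d\xi|$. Distributions on $\cP$ will be supported in the compact set of geodesics that meet $D$, where this measure has a controlled positive density. Functions that are even or odd under reversal are sections of line bundles over the space of unoriented geodesics. Our pseudodifferential operators act on these bundles. We call such an operator controlled if the required seminorms of its classical symbol and of its smooth remainder are controlled.

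A function $w$ on $\cP$ defines a function $W$ on the unit sphere bundle that is constant along geodesics. Let $W_0$ denote its fibre average. Santal\'o's formula reads
\[
\langle If,w\rangle=2\pi\langle f,W_0\rangle .
\]
In particular, $I\delta_x$ is the measure $q\,d\xi$ on the curve $L_x=\{(\xi,\eta(\xi,x))\}$.

A covector $\nu\ne0$ at $\gamma\in\cP$ defines a Jacobi field $J_\nu$: its value at $t$ is the pairing of $\nu$ with the velocity of the rotation of $\gamma$ about $\gamma(t)$. This field has at most one zero, whose location we call $z(\nu)$. The covector $\nu$ is conormal to $L_x$ exactly when $z(\nu)=x$. We use two standard qualitative facts \cite{PSU,SU}: the wave front set of $If$ lies in $\{z\in\operatorname{supp}f\}$, and $I^*I$ is elliptic.

For $j=0,1,2$, choose controlled cutoffs $\chi_j$, depending on $\rho$, that equal $1$ on $M_{8-2j}$ and are supported in $M_{7-2j}$. Set $\chi_j\circ z=0$ where $J_\nu$ has no zero. Then $\chi_j\circ z$ is a controlled symbol of order zero. Indeed, it varies only where $z\in\cC$, and there $J_\nu$ is controlled and has a simple zero.

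Let $X$ be the geodesic vector field, $X_\perp$ the orthogonal horizontal field, and $H$ the fibrewise Hilbert transform. With a suitable sign convention for $X_\perp$, the commutator formula of \cite{PU} gives
\begin{equation}\label{comm}
XHW=X_\perp W_0+(X_\perp W)_0 .
\end{equation}
For even $w$ only the first term is present. For odd $w$ only the second is, so $f_w:=XHW$ is a function of $x$ alone. For odd $w$ define
\begin{equation}\label{T}
T_jw(\gamma):=I(\chi_jf_w)(\gamma)=-\int_\gamma(X\chi_j)\,HW\,dt .
\end{equation}
The first expression shows that $T_jw$ is an X-ray transform. The second involves only the collar.

\begin{Lemma}\label{psido}
$T_j$ is a controlled pseudodifferential operator of order zero. Its principal symbol has modulus $2\chi_j\circ z$, and its microsupport lies in $\{z\in\operatorname{supp}\chi_j\}$.
\end{Lemma}

\begin{proof}
For odd $W$, the value $HW(x,v)$ is the principal value integral over $|s|<\pi/2$ of $W(x,e^{-is}v)/(\pi\sin s)$. In a chart of $\cP$, the geodesic crossing $\gamma$ at $\gamma(t)$ at angle $s$ is
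\[
\gamma'=\gamma+sZ(\gamma,t,s).
\]
Here $Z$ is controlled for $\gamma(t)\in\cC$, by Lemma \ref{collar}. The Jacobian of $(t,s)\mapsto\gamma'$ with respect to Liouville measure is $|\sin s|$, and two distinct unoriented geodesics cross at most once. So the kernel of $T_j$ is controlled away from the diagonal.

Near the diagonal, $|\det(Z,\p_tZ)|\ge c$, and $(s,t)$ serve as polar coordinates about $\gamma$. The kernel there is the principal value of
\[
|\gamma'-\gamma|^{-2}\,b\Big(\gamma,|\gamma'-\gamma|,\frac{\gamma'-\gamma}{|\gamma'-\gamma|}\Big),
\]
where $b$ is controlled and $b(\gamma,0,\cdot)$ is odd. This is the kernel of a controlled classical operator of order zero. Its principal symbol has modulus
\[
\Big|\int\frac{d}{dt}\chi_j(\gamma(t))\,\operatorname{sgn}J_\nu(t)\,dt\Big|=2\chi_j(z(\nu)).
\]

Finally, $T_jw$ is the X-ray transform of a distribution supported in $\operatorname{supp}\chi_j$. So every homogeneous term of the symbol vanishes outside $\{z\in\operatorname{supp}\chi_j\}$. Since the remainders in the symbol expansion are controlled, $T_j$ is smoothing there with controlled bounds.
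\end{proof}

The next proposition is the step from integral to pointwise estimates.

\begin{Proposition}\label{point}
Let $f$ be a distribution supported in $M_9$, and put $m_f(\zeta)=\langle f,q(\zeta,\cdot)\rangle$. Then
\[
\|m_f\|_{C^j}\le C\|If\|_{H^{-3}} .
\]
\end{Proposition}

\begin{proof}
Let $B$ be a controlled quantization of $\chi_1\circ z$. It is microsupported in $\{z\in M_5\}$, and $A=1-B$ is microlocally smoothing in the interior of $\{z\in M_6\}$.

For $x\in M_7$, the curve $L_x$ is controlled by Proposition \ref{L2}. Moreover, $A$ is smoothing on a conic neighbourhood, of size at least $c$, of its conormal bundle. Integration by parts gives $\|AI\delta_x\|_{H^s}\le C\|q(\cdot,x)\|_{H^{s'}}$, with $s'$ depending on $s$. Integrating in $x$ and using Proposition \ref{L2} again, we get
\begin{equation}\label{smooth}
\|AIv\|_{H^s}\le C\|v\|_{L^2}\qquad\text{if }\operatorname{supp}v\subset M_7 .
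\end{equation}

Put $h=If$. Since $T_2$ is elliptic on the microsupport of $B$, there are controlled operators $Q$, of order zero, and $R$, smoothing, with $T_2Q=B+R$. Set
\[
w=Qh,\qquad f_1=f-\chi_2f_w .
\]
Here $f_w$ and \eqref{T} extend to distributions by continuity. Then $If_1=Ah-Rh$. This is smooth, because the wave front set of $h$ lies in $\{z\in M_9\}$. By ellipticity of $I^*I$, $f_1$ is smooth, so \eqref{lin} gives
\[
\|f_1\|_{L^2}\le C\|Ah\|_{H^1}+C\|h\|_{H^{-3}} .
\]

On the other hand, $f=\chi_0f=\chi_0f_1+\chi_0f_w$, and hence
\[
h=I(\chi_0f_1)+T_0Qh .
\]
By Lemma \ref{psido}, $AT_0$ is a controlled smoothing operator. Applying $A$ and using \eqref{smooth}, we find
\[
\|Ah\|_{H^s}\le C\|Ah\|_{H^1}+C\|h\|_{H^{-3}} .
\]
Take $s>1$. The left side is finite, so the first term on the right can be absorbed by interpolation between $H^s$ and $H^{-3}$. Thus $\|Ah\|_{H^s}\le C\|h\|_{H^{-3}}$.

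Santal\'o's formula with $w=F(\xi)$ shows that $m_f(\zeta)$ is the integral of $h$, against the Liouville density, along the curve $\{\xi=\zeta\}$. The conormals to these curves have $z\in\p\hM$, so they stay at distance at least $c$ from the microsupport of $B$. Hence $Bh$ contributes at most $C\|h\|_{H^{-3}}$ to $\|m_f\|_{C^j}$. The contribution of $Ah$ has just been bounded.
\end{proof}

\begin{Proposition}\label{vert}
For $x\in D$ we have $\|q(\cdot,x)\|_{C^j}\le C$ and $q\ge c$.
\end{Proposition}

\begin{proof}
We may assume $x\in M_9$. The measure $I\delta_x$ has mass $2\pi$, so its $H^{-3}$ norm is controlled. Proposition \ref{point} with $f=\delta_x$ gives the first bound.

Put $\ell=\log q(\cdot,x)$ and $\Lambda=-\min\ell\ge0$. Fix $\xi$, and let $y$ be the first point of $M_9$ on the geodesic from $\xi$ to $x$. Define a distribution $f$ by integrating along this geodesic:
\[
\langle f,v\rangle=\int_y^xe^\perp(\xi,\cdot)\cdot\nabla v\,dt .
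\]
For even $w$, formula \eqref{comm} shows that $|\langle If,w\rangle|$ is $2\pi$ times the modulus of the increment of $HW$ from $y$ to $x$. On the circle over $x$, the function $W$ is bounded by $\|w\|_{L^\infty}$ and has Lipschitz constant at most $Ce^\Lambda\|w\|_{C^1}$. Splitting the Hilbert integral at angle $e^{-\Lambda}$ gives $|HW|\le C(1+\Lambda)\|w\|_{C^1}$ there. Over $y\in\cC$ the same bound holds without $\Lambda$. Therefore
\[
\|If\|_{H^{-3}}\le C(1+\Lambda).
\]

By \eqref{pq} and the second identity in \eqref{key},
\[
m_f(\zeta)=\p_\zeta\int_y^xU(\zeta)\cos\theta\,dt=-\p_\zeta\big[(S+S^*)(\xi,\zeta,\cdot)\big]_y^x .
\]
So Proposition \ref{point} gives $|\p_\zeta^2(S+S^*)(\xi,\zeta,x)|\le C(1+\Lambda)$. Evaluate this at $\zeta=\xi$. The term $\p_\zeta^2S^*$ is controlled there, because $q\le C$ and $|\xi-\eta|\ge c$. Taylor expansion gives
\[
\p_\zeta^2S\big|_{\zeta=\xi}=\tfrac13\ell''+\tfrac1{12}\big(\ell'^2+1-q^2\big).
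\]
Integrating in $\xi$, we obtain $\oint\ell'^2\,d\xi\le C(1+\Lambda)$. Since $q$ has mean one, $\ell$ vanishes somewhere, so $\Lambda^2\le2\pi\oint\ell'^2\,d\xi$. Hence $\Lambda\le C$.
\end{proof}

\subsection{Regularity in the medium}

\begin{Proposition}\label{crit}
$\displaystyle\int_D\oint\big(|\nabla U|^2+U^4\big)\,d\xi\,dA\le C$, and $\|K\|_{L^2(D)}\le C$.
\end{Proposition}

\begin{proof}
Write $U_j(x)=\|U(\cdot,x)\|_{H^j}$. These functions are controlled in $L^2(D)$ by Proposition \ref{L2}, and they are bounded on $\cC$. We first show that $U_0^2$ does not concentrate.

By \eqref{ricc} and \eqref{pq}, $\operatorname{div}(Ue)=-K$ and $\operatorname{div}(qe)=0$. Hence $\operatorname{div}(qUe)=-q(K+U^2)$. Since $q$ has mean one, the curvature cancels when we subtract and integrate in $\xi$:
\begin{equation}\label{hopf}
\oint qU^2\,d\xi=\operatorname{div}\oint(1-q)\,Ue\,d\xi .
\end{equation}
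Multiply by $\varphi^2$, where $\varphi$ has compact support in the interior of $D$, and integrate. As $c\le q\le C$, this gives
\[
\int\varphi^2U_0^2\,dA\le C\int|\nabla\varphi|^2\,dA .
\]

For a fixed source, $(r,p)$ are global coordinates on $D$, in which $g=dr^2+q^{-2}dp^2$. So $g$ is uniformly equivalent to the Euclidean metric in these coordinates, and the coordinate disc of radius $c$ about any point of $M_9$ lies in $D$. Taking a logarithmic cutoff for $\varphi$, we find that coordinate discs $V$ of small radius $\delta$ centred in $M_9$ satisfy
\begin{equation}\label{small}
\int_{2V}U_0^2\,dA\le\frac C{|\log\delta|}.
\end{equation}

Put $E=\int_D\oint|\nabla U|^2$, and apply Lemma \ref{energy} to $u=U$. Now $a=-K-U^2$, so $\p_\xi a=-2U\p_\xi U$, and
\[
E\le C+C\int_D\oint U^2(\p_\xi U)^2 .
\]
On the circle, $\|U\|_{L^\infty}^2\le CU_0U_1$ and $U_1^3\le CU_0^2U_3$. Therefore
\begin{equation}\label{quartic}
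\int_D\oint\big(U^2(\p_\xi U)^2+U^4\big)\le C\int_DU_0^3U_3\le C\|U_0\|_{L^6}^3 .
\end{equation}

Cover $M_9$ by discs $V$ as above whose doubles have bounded overlap. The planar inequality $\|v\|_{L^6}^6\le C\|v\|_{L^2}^2\|\nabla v\|_{L^2}^4$, applied after a cutoff, gives
\[
\int_VU_0^6\le C\int_{2V}U_0^2\cdot\Big(\int_{2V}|\nabla U_0|^2+\delta^{-2}U_0^2\Big)^2 .
\]
Sum over $V$, and use \eqref{small} and $|\nabla U_0|^2\le\oint|\nabla U|^2d\xi$. This yields
\[
\|U_0\|_{L^6}^3\le C+C|\log\delta|^{-1/2}(E+\delta^{-2}).
\]
For a small controlled $\delta$, the term in $E$ can be absorbed. Hence $E\le C$. The remaining bounds follow from \eqref{quartic} and \eqref{ricc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first choose isothermal coordinates. Let $z$ map $\hM$ conformally onto the closed unit disc, with $z(x_0)=0$ at a point where $\rho=5\e$. Write $g=e^{2\hat\sigma}|dz|^2$, so that $\Delta\hat\sigma=-K$.

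The function $z$ is bounded and harmonic, so it is controlled on a fixed neighbourhood of $\cC$. The function $-\log|z|$ is positive and harmonic for $0<\rho<5\e$, and it vanishes on $\p\hM$, where its flux is $2\pi$. Comparison with the harmonic measure of the annulus $0<\rho<2\e$ shows that $|z|\ge c$ at some point with $\rho=2\e$. Hence $|dz|\ge c$ at some point of $\cC$. Now $\hat\sigma$ is bounded below near $\cC$ and bounded above at one point. By Harnack's inequality and elliptic estimates, it is controlled on $\cC$.

Lemma \ref{sob} and Proposition \ref{crit} then control $\hat\sigma$ in $L^\infty(D)$. Its equation controls it in $H^2$ in the coordinate $z$.

From now on, derivatives and norms refer to $z$. Let $\|r\|_{s,j}$ be the norm of $\chi_0r$ in $H^s(\R^2;H^j_\xi)$. All derivatives of $r$ are controlled on the part of $D$ where $\chi_0\ne1$. The Euclidean Laplacian of $r$ is $e^{2\hat\sigma}U$, and $\nabla\hat\sigma$ is controlled in $L^4$. So Propositions \ref{L2} and \ref{crit} give
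\begin{equation}\label{start}
\|r\|_{2,j}\le C,\qquad\|r\|_{3,0}\le C .
\end{equation}

Suppose that $\|r\|_{l,0}\le C$ for some $l\ge3$. Interpolating with the first bound in \eqref{start}, for $j$ large, we have
\begin{equation}\label{interp}
\|r\|_{l-1/2,1}\le C,\qquad\|r\|_{l+1/2,1}\le C\|r\|_{l+1,0}^t\quad\text{for some }t=t(l)<1 .
\end{equation}
Apply $\p_z^\alpha$, a derivative of order $l$ in the two real coordinates, to the eikonal equation $|\nabla r|^2=e^{2\hat\sigma}$. With $u=\p_z^\alpha r$,
\[
2\nabla r\cdot\nabla u=\p_z^\alpha(e^{2\hat\sigma})-F .
\]
Here $F$ is a sum of products of two derivatives of $r$, of orders $l_1\le l_2$ with $l_1+l_2=l+2$ and $l_1\ge2$. In particular, $l_1\le l-1$ and $l_2\le l$.

The first term on the right does not depend on $\xi$. Lemma \ref{energy}, together with $q\ge c$, therefore gives
\[
\|r\|_{l+1,0}\le C+C\sum_{|\alpha|=l}\|\p_\xi F\|_{L^2}.
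\]
Since $H^1_\xi$ is an algebra and $H^{1/2}(\R^2)\subset L^4(\R^2)$, we obtain from \eqref{interp}
\[
\|\p_\xi F\|_{L^2}\le C\big(1+\|r\|_{l-1/2,1}\big)\big(1+\|r\|_{l+1/2,1}\big)\le C+C\|r\|_{l+1,0}^t .
\]
As $t<1$, it follows that $\|r\|_{l+1,0}\le C$. By induction, $r$ is controlled to any required order. So is $e^{2\hat\sigma}=|\nabla r|^2$, and hence $\hat\sigma$, on $z(D)$.

It remains to restrict to $M$. On the collar, $z$ is an isometry between two controlled metrics, so $z|_{\p M}$ is controlled. The map $z$ is injective and locally bi-Lipschitz on $D$, and $M$ is convex. Thus $|z(\xi)-z(\eta)|\ge c\,\G(\xi,\eta)$ for $\xi,\eta\in\p M$, and $z(M)$ is bounded by a controlled embedded curve. By the Kellogg--Warschawski theorem \cite{Po}, its Riemann map is controlled up to the boundary, together with its inverse, when normalized at the three marked points. The composition of this map with $z$ is $\phi$. This gives the stated bounds on $\sigma$, $\beta$ and $\beta^{-1}$.
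\end{proof}

\section{Stability and statistical inversion}\label{sec3}

\subsection{Stability estimates}

\begin{proof}[Proof of Theorem \ref{closed}]
A regular function has the form $\G=|e^{i\xi}-e^{i\eta}|\,a(\xi,\eta)$, with $a$ smooth, positive and symmetric. Both $a$ and $\mu/|e^{i\xi}-e^{i\eta}|$ depend continuously on $\G^2\in C^\infty$. So $[\G_{g_j}]_m$ is bounded for every $m$.

By Theorem \ref{main}, every subsequence has a further subsequence along which $\sigma_j,\beta_j,\beta_j^{-1}$ converge in $C^\infty$. Along it, $g_j^\flat$ converges to a smooth metric $g$ in normal form, and $\G_g=\G$.

The metric $g$ is simple. The lower bound on the curvature of the boundary passes to the limit, and so does the upper bound on the lengths of geodesics. The Jacobi field with $J=0$, $\dot J=1$ at the start of a chord is nonnegative along the chord, being a limit of such fields. It has no interior zero, because zeros are simple. It is positive at the far end by \eqref{entry}. So there are no conjugate points.

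By the theorem of Pestov and Uhlmann \cite{PU}, there is only one simple metric in normal form with boundary distance function $\G$. Hence the whole sequence converges. Finally, the forward map $g\mapsto\G_g^2$ is continuous in $C^\infty$ at simple metrics.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
(1) We use the following local result of Stefanov and Uhlmann \cite{SU}. Let $g$ be a smooth simple metric whose X-ray transform is injective on solenoidal $2$-tensors, and let $\vartheta<1$. Then the estimate
\[
\inf_\psi\|g_1-\psi^*g_2\|_{C^2}\le C\|\G_{g_1}-\G_{g_2}\|^\vartheta_{L^\infty}
\]
holds for all $g_1,g_2$ in a $C^\infty$ neighbourhood of $g$. The injectivity hypothesis holds on every simple surface \cite{Sh,PSU}.

Suppose that (1) fails along a sequence of pairs, which we may take in normal form. By Theorems \ref{main} and \ref{closed}, after passing to a subsequence the two members converge to simple metrics $g$ and $g'$. The left side of the estimate stays bounded, so the differences of the data tend to zero. Hence $\G_g=\G_{g'}$, and $g=g'$ by \cite{PU}. This contradicts the local result at $g$.

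(2) The map $\phi$ is the same for all metrics conformal to $\bar g$. So Theorem \ref{main} bounds $\log n_j$ in $C^{k'}$, for any given $k'$, once $m$ is large. Apply \eqref{mukh} in the coordinate $\phi$. The function $\G_{g_1}-\G_{g_2}$ is smooth on the closed annulus $0\le\eta-\xi\le2\pi$, with bounds to high order. Interpolation bounds its $H^1$ norm by a power, arbitrarily close to $1$, of its $L^2$ norm. Interpolating $n_1-n_2$ between $L^2$ and $C^{k'}$ completes the proof.
\end{proof}

\subsection{Statistical inversion}

\begin{proof}[Proof of Corollary \ref{stat}]
For $g\in\mathcal G(\mathbf A)$, the function
\[
F_g=\log\G_g-\log|e^{i\xi}-e^{i\eta}|
\]
is bounded in every $C^j$ norm on the torus. Fix $\omega<\omega'<1/2$. By \cite{Sto}, there is a regression estimator $\widetilde F_N$ with
\[
P^N_{g_0}\big(\|\widetilde F_N-F_{g_0}\|_{L^\infty}>N^{-\omega'}\big)\to0 .
\]
Choose a countable dense subset of the normal forms in $\mathcal G(\mathbf A)$. Let $\hat g_N$ be its first member that minimizes $\|F_g-\widetilde F_N\|_{L^\infty}$ over the subset to within $1/N$. By the triangle inequality, $\|\G_{\hat g_N}-\G_{g_0}\|_{L^\infty}\le CN^{-\omega'}$ with probability tending to one. Now apply Theorem \ref{stable}(1) with $\vartheta>\omega/\omega'$.
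\end{proof}

\end{document}
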